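\documentclass[11pt,a4paper]{article}
\usepackage[body={16cm,23cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\q}{\mathrm{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dlog}{d\!\log}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Baxter Q-Operators for Non-Compact Spin Chains\\[1mm]
and Compactness of Hecke Operators}\\[8mm]
\textbf{Abstract}
\end{center}

\noindent
We construct Baxter $\Q$-operators for spin chains with principal series representations, in any rank, as absolutely convergent averages of unitary operators. We prove that they are compact, normal and mutually commuting. They therefore have a complete orthonormal basis of eigenstates at fixed global charges. The same construction gives the Hecke operators of the analytic Langlands correspondence for $PGL(L)$ on $\PP^1$ with marked points. This proves the compactness conjecture of Etingof, Frenkel and Kazhdan in genus zero for every $L$, over every local field of characteristic zero. Over $\C$ we derive Baxter's equation and a determinant formula for the higher $\Q$-operators. We show that every eigenvalue comes from an oper with real monodromy, and we express the largest one through the hyperbolic metric.

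\section{Introduction and Overview}

Baxter's method \cite{Baxter} solves an integrable model by constructing commuting operators whose eigenvalues obey functional relations and have known analytic properties. For compact $\mathfrak{gl}(n)$ chains this programme was carried out in \cite{BFLMS}. There all $\Q$-operators are determinants of elementary, ``partonic'' ones, and the Bethe equations follow. That paper closes by pointing to non-compact chains.

The best known of these is the $SL(2,\C)$ magnet of high energy QCD \cite{Lipatov}. Its $\Q$-operators and their higher rank analogues are known \cite{DKM,DM}. So are, for $SL(2,\C)$, quantization conditions \cite{JW} and the unitarity of separation of variables \cite{Manashov}. In infinite dimensions, however, functional relations leave open whether the spectrum is discrete and whether the eigenstates are complete.

The same question is the basic analytic problem of the Langlands correspondence over local fields. Following \cite{BK}, Etingof, Frenkel and Kazhdan \cite{EFK1} define Hecke operators on half-densities on the moduli space of bundles on a curve. These play the role of $\Q$-operators \cite{EFK3}. Their \emph{compactness conjecture} says that the Hecke operators extend to commuting compact normal operators with trivial common kernel. Over $\C$ the spectrum should consist of the opers with real monodromy. For $PGL(2)$ on $\PP^1$ with marked points, compactness and the embedding of the spectrum into real opers were proved in \cite{EFK2}, and the converse is treated in \cite{AT}. We know of no earlier proof of compactness for $PGL(L)$ with general $L$.

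In this paper we treat both problems at once. The length $L$ of the chain becomes the rank of the bundle, and the twist parameters become marked points.

Let $F$ be a local field of characteristic zero with normalized absolute value $|\cdot|$. For $F=\C$ this means $|z|=z\bar z$, and we use the measure $d^2z/\pi$. Fix $L\ge2$ and distinct numbers $t_1=1,t_2,\dots,t_n\in F^\times$, where $n\ge1$. Put $X=F^\times\setminus\{t_1,\dots,t_n\}$, $\one=(1,\dots,1)^T$ and
\begin{equation}
\Gamma=\{(\gamma_1,\dots,\gamma_n)\in GL_L(F)^n:\ \gamma_1\one=\one\}.
\end{equation}
The quantum space $\Hs$ carries a representation $U=\sigma\otimes\pi_2\otimes\dots\otimes\pi_n$ of $\Gamma$. Here the $\pi_a$ are arbitrary irreducible unitary representations of $GL_L(F)$, and $\sigma$ is one of $GL(F^L/F\one)$.

The main examples arise from flag varieties $Y_1,\dots,Y_n$ of $F^L$, where the flags in $Y_1$ include a line. Let $T$ be the diagonal torus. We take square integrable half-densities on $T\backslash(Y_1\times\dots\times Y_n)$, possibly twisted by unitary characters. Using $T$ to move the line to $F\one$, we obtain a space $\Hs$ as above.
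\begin{enumerate}[(a)]
\item Complete flags with trivial characters give the Hilbert space of \cite{EFK1,EFK2} for $PGL(L)$ on $\PP^1$ with marked points $0,\infty,t_1,\dots,t_n$, in one component of the moduli space.
\item For $F=\C$ and all $Y_a=\PP^{L-1}$, a state is a function of an $L\times n$ matrix which is homogeneous in each row $Z_j$ and in each column. This is the homogeneous $GL(n,\C)$ chain with twist $\mathrm{diag}(t_1,\dots,t_n)$ at fixed Cartan charges. Each site carries a degenerate principal series representation.
\item For $F=\C$, $n=1$ and flags of dimensions $1,\dots,r$, we get the periodic $SL(r,\C)$ chain at fixed total spin. The QCD magnet is the case $r=2$.
\end{enumerate}

Let $S$ act in the $a$-th factor as the cyclic shift with corner entry $t_a$, and let $y=\mathrm{diag}(y_1,\dots,y_L)$. The partonic $\Q$-operator is
\begin{equation}\label{Q1}
\Q_1(x)=|1-x|^{1/2}\int_{y_1\cdots y_L=x}
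U\big((1-y)^{-1}(S-y)\big)\,\frac{d^\times y}{\prod_j|1-y_j|^{1/2}},\qquad x\in X,
\end{equation}
where $d^\times y=\prod_{j<L}dy_j/|y_j|$. Its adjoint averages over the substitutions $Z_j\to(Z_{j+1}-y_jZ_j)/(1-y_j)$, as the $\Q$-operator of \cite{DKM} does. The usual spectral parameter is Mellin dual to $x$. The higher operators $\Q_k(x)$, $k\le L$, are similar integrals over Grassmannians, defined in \eqref{Qdef}. The last one, $\Q_L(x)$, is a nonzero scalar.

\begin{theorem}\label{T1}
For $x\in X$ and $0<k<L$ the integral $\Q_k(x)$ converges absolutely and is a compact operator. All these operators and their adjoints commute. The space $\Hs$ is an orthogonal sum of finite-dimensional joint eigenspaces, and on none of them does $\Q_1(x)$ vanish for all $x$. In particular, the compactness conjecture holds for $PGL(L)$ on $\PP^1$ with at least three $F$-rational marked points.
\end{theorem}

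\begin{theorem}\label{T2}
Let $F=\C$ and let $\q_k(x)$ be the eigenvalues on a joint eigenspace. They are smooth, and
\begin{equation}\label{det}
\q_k(x)=(-1)^{k(k-1)/2}\det\big\Vert\,\partial^{a}\bar\partial^{b}\,\q_1(x)\,\big\Vert_{0\le a,b<k},\qquad 1\le k\le L .
\end{equation}
The function $\q_1$ satisfies Baxter's equation $\D\q_1=0$ for a unique holomorphic operator $\D=\theta^L+\sum_{r<L}\theta^r\,b_r(x)$, where $\theta=x\partial$. This operator is Fuchsian, with singular points among $0,\infty,t_1,\dots,t_n$. The $b_r(x)$ are the eigenvalues of the Gaudin Hamiltonians, in the sense of \eqref{weak}. The projective monodromy of $\D$ is equivalent to its complex conjugate.
\end{theorem}

The Gaudin Hamiltonians correspond to the conserved charges of the chain under $(\mathfrak{gl}(L),\mathfrak{gl}(n))$ duality, see \cite{MTV}. Our proofs do not use this.

In case (a) we call such a Fuchsian operator an \emph{oper} if all its exponents equal $0$ at $x=0,\infty$ and $(L-1)/2$ at each $t_a$. An oper is \emph{real} if its monodromy representation is isomorphic to its complex conjugate.

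\begin{theorem}\label{T3}
In case (a) with $F=\C$, the map from joint eigenvalues to the operators $\D$ is an injection into the set of real opers. That set is discrete. If $4\,dx\,d\bar x/\lambda^2$ is the complete metric of curvature $-1$ on $X$, then
\begin{equation}\label{norm}
\Vert\Q_1(x)\Vert=\frac{1}{(L-1)!}\left(\frac{\lambda(x)}{|x|^{1/2}}\right)^{L-1},
\end{equation}
and this is the eigenvalue of a non-degenerate positive eigenstate.
\end{theorem}

We do not prove, for $L>2$, that all eigenspaces are one-dimensional or that every real oper occurs.

From \cite{EFK2} we take the strategy of writing a Hecke operator as an average of unitary operators, studying convolution powers, and letting $x$ approach a marked point. The link between the top eigenvalue and uniformization for $L=2$ is also there. The oper equation for unramified Hecke operators is in \cite{EFK1}. The new ingredients are a gauge by periodic difference operators that works in every rank, a convergence proof for all $k$ based on two logarithmic forms, and the derivation of \eqref{det} by fusion.

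\section{Periodic Difference Operators}\label{sec:diff}

Let $\E_z$ be the space of sequences $(f_j)_{j\in\mathbb Z}$ with $f_{j+L}=zf_j$, with coordinates $f_1,\dots,f_L$, and let $(Sf)_j=f_{j+1}$. An operator $g=\sum_{r=0}^ka_rS^r$ with $L$-periodic coefficients acts on $\E_z$ by a matrix $g(z)$ which is polynomial in $z$, cf.~\cite{vMM}. The torus $T$ consists of the invertible operators of order zero.

Call $g$ \emph{regular} if $a_0$ and $a_k$ have no zero entries. Its kernel on all sequences then has dimension $k$. The eigenvalues $x_1,\dots,x_k$ of $S^L$ on this kernel are the \emph{multipliers} of $g$. Comparing roots and leading coefficients gives
\begin{equation}\label{floq}
\det g(z)=\pm\prod_{j=1}^La_k(j)\ \prod_{a=1}^k(z-x_a).
\end{equation}

For an $S^L$-stable space $V$ of sequences with basis $f^1,\dots,f^k$, put $\Delta_j(V)=\det\Vert f^a_{j+b-1}\Vert_{1\le a,b\le k}$. The space $V$ is the kernel of a regular operator exactly when all $\Delta_j(V)\ne0$. If also all $\Delta_j(V,\one)\neq0$, there is a unique such operator fixing the constant sequence $\one$, namely
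\begin{equation}
(g_Vf)_j=\Delta_j(V,f)/\Delta_j(V,\one).
\end{equation}
When its multipliers avoid the $t_a$, we regard $g_V$ as the element $(g_V(t_1),\dots,g_V(t_n))$ of $\Gamma$.

Now let $V\in\Gr_k(\E_x)$ be the row space of a $k\times L$ matrix $A$. Let $dV$ be the quotient of $dA$ by the Haar form $dh/(\det h)^k$ of $GL_k$. We define two volume forms on the Grassmannian,
\begin{equation}\label{forms}
\Omega=\frac{dV}{\prod_{j=1}^L\Delta_j(V)},\qquad
\Omega'=(S-1)^*\Omega=\pm\det g_V(1)\;\Omega .
\end{equation}
The last equality follows from \eqref{floq} and $\Delta_j(V,\one)=\pm\Delta_j((S-1)V)$. The form $\Omega$ is invariant under $T$, and $\Omega'$ is invariant under $T'=(S-1)^{-1}T(S-1)$. Up to a power of $x$, each is a wedge product of logarithmic differentials of rational functions. This is familiar from scattering amplitudes \cite{ABCGPT}, and we check it in Appendix~\ref{app:log}.

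Let $\nu_k(x)$ be the image in $\Gamma$ of the measure
\begin{equation}
|\Omega|^{1/2}|\Omega'|^{1/2}=|\det g_V(1)|^{1/2}\,|\Omega|
\end{equation}
under $V\mapsto g_V$. The $\Q$-operators are
\begin{equation}\label{Qdef}
\Q_k(x)=\int_\Gamma U(\gamma)\,d\nu_k(x)(\gamma).
\end{equation}
For $k=1$ the variables $y_j=f_{j+1}/f_j$ give \eqref{Q1}. For $k=L$ the measure is a mass $|x|^{-L(L-1)/2}$ at the central element $(S^L-x)/(1-x)$.

We will use the following properness property.

\smallskip\noindent
(P) \emph{Let $k<nL$. The operators $g_V$ of order $k$ with image in a given compact subset of $\Gamma$ and multipliers in a given compact subset of $X$ form a compact set.}
\smallskip

\noindent
Indeed, the matrices $g(t_a)$ determine the coefficients linearly, so the coefficients are bounded. Since $\det g(1)$ stays away from zero, \eqref{floq} at $z=1$ and $z=0$ keeps $\prod_ja_k(j)$ and $\prod_ja_0(j)$ away from zero. Limits are therefore regular.

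\section{Fusion and Inversion}\label{sec:fusion}

Let $V$ be a direct sum of subspaces of several $\E_x$, with multipliers $x_1,\dots,x_k$. We define $\Omega(V)$ by \eqref{forms}, where $dV$ is the product over the summands. Let $W\in\Gr_l(\E_{x'})$ with $x'\ne x_a$. Comparing kernels gives $g_{g_VW}\,g_V=g_{V\oplus W}$. For first order operators this is the commutation of whirls in \cite{LP}.

Let $m$ be the monic operator with kernel $V$. Column operations give $\Delta_j(mW)=\Delta_j(V\oplus W)/\Delta_j(V)$, and \eqref{floq} gives $d(mW)=\pm\prod_a(x'-x_a)^l\,dW$. The operators $m$ and $g_V$ differ by an element of $T$, so
\begin{equation}\label{fusion}
\Omega(V)\wedge\Omega(g_VW)=\pm\prod_{a=1}^k(x'-x_a)^l\ \Omega(V\oplus W).
\end{equation}
The weight $|\det g(1)|^{1/2}$ is multiplicative. For $V\subset\E_x$ the right side of \eqref{fusion} is symmetric in $V$ and $W$ up to sign. Hence
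\begin{equation}\label{comm}
\nu_l(x')*\nu_k(x)=\nu_k(x)*\nu_l(x'),\qquad x\ne x'.
\end{equation}

Next we invert $g_V$. Let $0<k<L$ and $B=\mathbb A^1\setminus\{0,1\}$. Let $\mathcal Y_k\subset\Gr_k\times B$ be the open set where all $\Delta_j(V)$ and $\Delta_j(V,\one)$ are nonzero. Since $S^L-x$ annihilates $V$, we can write $S^L-x=(1-x)\,h\,g_V$. The operator $h$ is regular and fixes $\one$. It commutes with $g_V$ because $S^L-x$ is central. So $h=g_{V^\vee}$ with $V^\vee=g_V\E_x$, and $V\mapsto V^\vee$ is an isomorphism $\mathcal Y_k\to\mathcal Y_{L-k}$ commuting with $S$.

The ratio $\Omega(V^\vee)/\Omega(V)$ is a unit on $\mathcal Y_k$. Up to a unit on $B$, it is thus a monomial of degree zero in the $2L$ distinct irreducible sections $\Delta_j(V)$, $\Delta_j(V,\one)$. Symmetry under $S$ makes the exponents independent of $j$, so
\[
\Omega(V^\vee)=u(x)\,\big(\det g_V(1)\big)^{p}\,\Omega(V)
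\]
with $p\in\mathbb Z$ and $u$ a unit on $B$. The left side is a logarithmic form and has at most simple poles on $\Gr_k$. This forces $p\in\{0,1\}$. The same argument for $\Omega'(V^\vee)$ forces $p-1\in\{0,1\}$. Therefore $p=1$, and the measure defining $\nu_{L-k}(x)$ pulls back to $|u(x)|$ times the one defining $\nu_k(x)$. Once convergence is known, it follows that
\begin{equation}\label{adj}
\Q_k(x)^*=c_k(x)\,\Q_{L-k}(x),\qquad c_k(x)=|u(x)|^{-1}\prod_{a=2}^n\omega_a\Big(\frac{1-x}{t_a-x}\Big),
\end{equation}
where $\omega_a$ is the central character of $\pi_a$.

\section{Convergence and Compactness of the $\Q$-operators}\label{sec:compact}

This section proves Theorem~\ref{T1}. The identification with Hecke operators is given in Appendix~\ref{app:hecke}.

\subsection*{Convergence}

We show that \emph{the total mass of $\nu_k(x)$ is finite and locally bounded in $x$}. Fix $x_0\in X$ and consider on $\Gr_k\times B$ the forms
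\[
\eta=\Omega\wedge\dlog(x-x_0),\qquad \eta'=\Omega'\wedge\dlog(x-x_0).
\]
By Hironaka's theorem there is a proper birational map $Y\to\Gr_k\times B$, with $Y$ smooth, such that the divisors of $\eta$, $\eta'$ and $x-x_0$ are supported on one simple normal crossing divisor. Both forms are logarithmic, so they have at most simple poles on $Y$.

Suppose both have a pole along a prime divisor, over the algebraic closure, and let $Z$ be its image in $\Gr_k\times B$. On any model dominating $Y$, a polar divisor of $\eta$ lies over a stratum of the polar divisor on $Y$. So only finitely many subvarieties of $\Gr_k\times B$ are images of polar divisors of $\eta$. The connected group $T$ preserves $\eta$ and hence preserves each of them. Thus $Z$ is $T$-stable. In the same way its fibres over $B$ are $T'$-stable.

These two tori generate $GL(\E_x)$. Indeed, the $i$-th column of $(S-1)^{-1}e_{ii}(S-1)$ has no zero entry, so the Lie algebra they generate contains all matrix units $e_{ji}$. Every nonempty fibre of $Z$ is therefore the whole Grassmannian. It follows that the only common pole of $\eta$ and $\eta'$ is the strict transform of $\{x=x_0\}$.

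Near an $F$-point of $Y$ over $x_0$ we can now choose coordinates in which
\[
x-x_0=c\prod_iz_i^{m_i},\qquad |\eta|^{1/2}|\eta'|^{1/2}\le C\prod_i|z_i|^{\alpha_i}\,d^\times z_i .
\]
All $\alpha_i\ge\frac12$, except that the strict transform, if present, has $\alpha_i=0$ and $m_i=1$. To integrate over the fibre at $x\ne x_0$ we solve for one coordinate with $m_i>0$, taking that of the strict transform if it is present. The remaining integral converges uniformly in $x$. By properness finitely many charts suffice. Fatou's lemma gives the bound at $x_0$ itself.

By (P), $\nu_k(x)(\varphi)$ is continuous in $x$ for $\varphi\in C_c(\Gamma)$. The bound on the mass extends this to continuous $\varphi$ vanishing at infinity. So \eqref{comm} also holds for $x=x'$. Together with \eqref{adj}, this shows that all $\Q_k(x)$ and their adjoints commute.

\subsection*{Compactness}

Fix $x$ and $0<k<L$, and let $\bar\Gamma=PGL_{L-1}\times PGL_L^{n-1}$, a quotient of $\Gamma$. Consider the products of $m$ elements $g_V^{-1}g_{V'}$. Their Zariski closures in $\bar\Gamma$ are irreducible and increase with $m$, so they stabilize at a connected subgroup $K$. We claim that $K=\bar\Gamma$.

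The Lie algebra of $K$ contains the image of $\xi(z)=g_V(z)^{-1}\delta g_V(z)$ for every variation $\delta V$. By Section~\ref{sec:fusion}, $g_V^{-1}=\frac{1-x}{z-x}h$. So $\xi$ has at most a simple pole at $z=x$, with residue in $\mathrm{Hom}(\E_x/V,V)$. It is regular elsewhere on $\PP^1$, upper triangular at $0$ and lower triangular at $\infty$. Therefore
\begin{equation}
\xi(z)=\xi_R(z):=\rho(z)R-R_--d_R,\qquad \rho(z)=\frac{x}{x-z},
\end{equation}
where $R\in\mathrm{Hom}(\E_x/V,V)$ has strictly lower triangular part $R_-$, and the diagonal matrix $d_R$ is fixed by $\xi(1)\one=0$.

The map $\delta V\mapsto R$ is injective, and hence bijective by dimension. As $V$ varies these $R$ span $\mathfrak{sl}(L)$. The formula for $\xi_R$ does not involve $V$, so we obtain $\xi_R$ for every traceless $R$.

The numbers $\rho_a=\rho(t_a)$ are distinct and differ from $0$ and $1$. For traceless diagonal $H$ and for $i\ne j$ we have
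\[
\xi_H=(\rho-\rho_1)H,\qquad \xi_{e_{ij}}=(\rho-[i>j])\,e_{ij}-(\rho_1-[i>j])\,e_{ii},
\]
where a bracket equals $1$ if its content is true and $0$ otherwise. Commute $\xi_{e_{ij}}$ repeatedly with $\xi_H$. A Vandermonde determinant then isolates $e_{ij}$ in each factor $a\ge2$, so $K\supset PGL_L^{n-1}$. In the first factor the matrices $e_{ij}-e_{ii}$ span the annihilator of $\one$. This proves the claim.

For large $m$ the product map to $\bar\Gamma$ is thus dominant, and so it is a submersion almost everywhere. Hence $(\Q_k^*\Q_k)^m$ is the integral of $U$ against a finite measure whose image in $\bar\Gamma(F)$ is absolutely continuous. Convolve this measure with a compactly supported function on the centre of $GL_{L-1}\times GL_L^{n-1}$ which acts as $1$. We get $(\Q_k^*\Q_k)^m=U(\phi)$ for an integrable function $\phi$ on this reductive group.

By theorems of Harish-Chandra and Bernstein \cite{CCR}, integrable functions on a reductive group over a local field act by compact operators in every irreducible unitary representation. So $(\Q_k^*\Q_k)^m$ is compact, and then so is $\Q_k(x)$.

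\subsection*{The limit $x\to\infty$}

In the variables $z_j=1/y_j$ we have $g=(1-z)^{-1}(1-zS)$. The measure in \eqref{Q1} becomes $|1-1/x|^{1/2}\prod_jw(z_j)\,d^\times z$ on $\prod_jz_j=1/x$, where $w(z)=|1-z|^{-1/2}$.

For small $\epsilon$ split $w=w_0+w_1$ into the parts supported on $|z|\le\epsilon$ and $|z|>\epsilon$. Both $w_1$ and its products with powers of $\log|z|$ are integrable for $d^\times z$. The convolution power $w_0^{*p}(z)$ is bounded by $C(1+\log^+|1/z|)^{p-1}$. So the terms containing both $w_0$ and $w_1$ contribute $O(\log^{L-2}|x|)$, and $w_1^{*L}$ contributes nothing for large $|x|$.

The region where all $|z_j|\le\epsilon$ has volume asymptotic to $c_F\log^{L-1}|x|$, with $c_F>0$ and $c_\C=1/(L-1)!$. On this region $g$ and $w$ tend uniformly to $1$ as $\epsilon\to0$. Therefore
\begin{equation}\label{asym}
\frac{\Q_1(x)}{c_F\log^{L-1}|x|}\ \longrightarrow\ 1\qquad\text{strongly as }x\to\infty .
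\end{equation}
In particular the $\Q_1(x)$ have no common kernel. The spectral theorem for commuting compact normal operators now gives the decomposition in Theorem~\ref{T1}.

\section{Baxter's Equation}\label{sec:baxter}

From now on $F=\C$. We use the method of column determinants and Manin matrices \cite{Talalaev}.

Let $G=GL_L(\C)^n$, which contains $T$ diagonally. Let $\varepsilon$ be the functional that evaluates a function on $G$ at $g=\tau(S-y)$, where $\tau\in T$. Put $x=y_1\cdots y_L$, $f_j=y_1\cdots y_{j-1}$, $D_i=y_i\,\partial/\partial y_i$ and $r^a_{ij}=\rho_a-[i<j]$. Solving a first order recursion gives
\[
g(t_a)^{-1}D_i\,g(t_a)=\sum_j\frac{f_j}{f_i}\,r^a_{ij}\,e_{ji}.
\]
Let $J^a_{ij}$ act on functionals by composition with the holomorphic left-invariant vector field $e_{ji}$ of the $a$-th factor. For each $a$ these operators satisfy the $\mathfrak{gl}(L)$ relations. The last formula says that
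\begin{equation}\label{M}
\sum_jM_{ij}\,\varepsilon=0,\qquad M_{ij}=\delta_{ij}D_i-\frac{f_j}{f_i}\sum_ar^a_{ij}J^a_{ij}.
\end{equation}

We have $D_i\rho_a=\rho_a-\rho_a^2$ and $D_if_j=[i<j]f_j$. Checking the four possible positions of $k$ and $l$ relative to $i$ gives
\[
D_i\Big(\frac{f_l}{f_k}\,r^a_{kl}\Big)=-\frac{f_l}{f_k}\,r^a_{ki}\,r^a_{il},\qquad i\ne k .
\]
With $N_{kil}=(f_l/f_k)\sum_ar^a_{ki}r^a_{il}J^a_{kl}$ it follows, for $i\neq k$, that
\[
[M_{ij},M_{kl}]=\delta_{ij}N_{kil}-\delta_{kl}N_{ikj}+\delta_{jk}N_{ikl}-\delta_{il}N_{kij}=[M_{kj},M_{il}].
\]
So for Grassmann variables $\chi_i$ the elements $\kappa_j=\sum_i\chi_iM_{ij}$ anticommute. Multiplying $\sum_j\kappa_j\varepsilon=0$ by $\kappa_1\cdots\kappa_{L-1}$ yields
\begin{equation}\label{cdet}
\sum_{s\in S_L}\mathrm{sgn}(s)\,M_{s(1)1}\cdots M_{s(L)L}\ \varepsilon=0 .
\end{equation}
In each term the factors $f_j$ cancel, at the cost of integer shifts of the $D_i$. Move all $D_i$ to the left. The operator becomes $D_1\cdots D_L$ plus terms of lower degree, whose coefficients are rational in $x$ and $T$-invariant.

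Let $\mu_x$ be the measure $d^\times\tau\,d^\times y$ on the set of all $\tau(S-y)$ with $\prod_jy_j=x$. Apply \eqref{cdet} to $\varphi\in C_c^\infty(G)$ and integrate over $\tau$ and $y$ against a test function of $x\in X$. As in (P), the integrand has compact support. After integration by parts each $D_i$ becomes $\theta$, so
\begin{equation}\label{odeG}
\theta^L\mu_x(\varphi)+\sum_{r<L}\theta^r\mu_x\big(B_r(x)\varphi\big)=0
\end{equation}
as distributions in $x$. This defines the left-invariant operators $B_r(x)$, the trigonometric Gaudin Hamiltonians. They commute with right translations by $T$.

We now transfer \eqref{odeG} to $\Gamma$. The set $\Gamma T\cong\Gamma\times T$ is open in $G$, and $\mu_x$ is invariant under $T$ on both sides. Its quotient by the left action is $|\Omega|$. Along $\Gamma$ the differentials of the two gauge functions $g(1)\one$ and $g(1)^{-1}\one$ differ by the matrix $-g(1)^{-1}$. So the quotient by the right action is $|\det g(1)|\,|\Omega|$.

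For a function $\varphi$ on $\Gamma$ put $\tilde\varphi(\gamma\tau)=|\det\gamma_1|^{-1/2}\varphi(\gamma)$. The integral of $\tilde\varphi$ against the right quotient of $\mu_x$ is $\nu_1(x)(\varphi)$. Through $\varphi\mapsto\tilde\varphi$ the $B_r(x)$ become left-invariant operators on $\Gamma$, which we denote by the same letters. We obtain
\begin{equation}\label{ode}
\theta^L\nu_1(x)(\varphi)+\sum_{r<L}\theta^r\nu_1(x)\big(B_r(x)\varphi\big)=0,\qquad\varphi\in C_c^\infty(\Gamma).
\end{equation}
On smooth vectors of $\Hs$ these operators act through $U$. In examples (a)--(c) this is their natural action on $T$-invariant half-densities, since $\det\gamma_1$ is the Jacobian of $\gamma_1$ on $\PP^{L-1}$ at the point $\C\one$.

Let $\mathcal B$ be the space of smooth functions on $\Gamma$ which are bounded together with all their left-invariant derivatives. It contains $\langle w,U(\gamma)v\rangle$ whenever $v$ is a smooth vector. Convolving indicator functions of growing compact sets with a fixed bump function gives cutoffs $\zeta_R\to1$ which are bounded in $\mathcal B$. By dominated convergence \eqref{ode} holds for all $\varphi\in\mathcal B$.

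\section{Functional Relations}\label{sec:func}

We now prove \eqref{det}. For $k\le L$ and $\varphi\in\mathcal B$ put
\[
I_\varphi(x_1,\dots,x_k)=\big(\nu_1(x_k)*\dots*\nu_1(x_1)\big)(\varphi).
\]
This function is locally bounded and symmetric. By \eqref{ode} it satisfies $\theta_a^LI_\varphi=-\sum_{r<L}\theta_a^rI_{B_r(x_a)\varphi}$ for every $a$. The system $(\theta_1^L,\dots,\theta_k^L)$ is elliptic, so each use of these equations gains one local Sobolev derivative for all $\varphi$ at once. Thus $\varphi\mapsto I_\varphi$ maps bounded subsets of $\mathcal B$ to bounded subsets of $C^\infty(X^k)$. In particular $I_{\zeta_R\varphi}\to I_\varphi$ with all derivatives.

Let $\mathcal V=\prod_{a<b}(\partial_a-\partial_b)(\bar\partial_a-\bar\partial_b)$. We claim that
\begin{equation}\label{limit}
(\mathcal V I_\varphi)(x,\dots,x)=(-1)^{k(k-1)/2}\,k!\ \nu_k(x)(\varphi).
\end{equation}
By the above it suffices to treat compactly supported $\varphi$. We may assume $n\ge2$, after adding a point $t_2\neq x$ with the trivial representation. Then (P) applies.

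Parametrize an $S^L$-stable space $V$ with a basis by the $k\times L$ matrix $A$ of its first $L$ entries and the matrix $\mathsf M\in GL_k$ of $S^L$. The group $GL_k$ acts freely and properly by $(A,\mathsf M)\mapsto(hA,h\mathsf Mh^{-1})$ on the set where $g_V$ is defined. Multiply $|\det g_V(1)|^{1/2}\varphi(g_V)$ by a cutoff in the characteristic polynomial of $\mathsf M$, equal to $1$ near $(z-x)^k$. By (P) the result has compact support modulo $GL_k$. It is therefore the integral over $GL_k$ of a compactly supported smooth function $\Phi(A,\mathsf M)$. Put
\[
\Psi(\mathsf M)=\int\frac{\Phi(A,\mathsf M)\,dA}{\prod_{j=1}^L|\Delta_j(V)|}\,,\qquad \Psi\in C_c^\infty(\mathfrak{gl}_k(\C)).
\]
By definition $\nu_k(x)(\varphi)=\Psi(x\cdot1)$. For distinct $x_a$ near $x$, iterating the fusion formula \eqref{fusion} gives
\begin{equation}\label{orb}
I_\varphi(x_1,\dots,x_k)=\prod_{a<b}|x_a-x_b|\int_{GL_k/(\C^\times)^k}\Psi\big(h\,\mathrm{diag}(x_1,\dots,x_k)\,h^{-1}\big)\,dh .
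\end{equation}

We now use the limit formula of Gelfand--Naimark and Harish-Chandra \cite{HC}. For a Schwartz function $\Psi$ on $\mathfrak{gl}_k(\C)$, the right side of \eqref{orb} extends smoothly to $\C^k$. Its image under $\mathcal V$ at $(x,\dots,x)$ equals $c\,\Psi(x\cdot1)$, where $c$ does not depend on $\Psi$.

To find $c$, take $\Psi=e^{-\mathrm{tr}\,\mathsf M^*\mathsf M}$. Schur triangularization evaluates \eqref{orb} as $e^{-\sum x_a\bar x_a}$ times the volume $\prod_{j<k}1/j!$ of the flag manifold. For any smooth function $q$,
\begin{equation}\label{vdm}
\mathcal V\prod_aq(x_a)\Big|_{x_a=x}=k!\,\det\Vert\partial^a\bar\partial^bq(x)\Vert_{0\le a,b<k}.
\end{equation}
For $q=e^{-x\bar x}$ the determinant at $0$ is $\prod_{j<k}(-1)^jj!$. Hence $c=(-1)^{k(k-1)/2}k!$, which proves \eqref{limit}.

Let $w$ be a joint eigenvector, $v$ a smooth vector and $\varphi=\langle w,U(\cdot)v\rangle$. Then $I_\varphi=\langle w,v\rangle\prod_a\q_1(x_a)$. Choosing $\langle w,v\rangle\ne0$, we see that $\q_1$ is smooth, and \eqref{limit} and \eqref{vdm} give \eqref{det}.

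Jacobi's identity for determinants turns \eqref{det} into
\begin{equation}\label{toda}
\q_{k+1}\q_{k-1}=\partial\q_k\,\bar\partial\q_k-\q_k\,\partial\bar\partial\q_k,\qquad 0<k<L,\quad \q_0=1 .
\end{equation}
This Toda system takes the place of the Hirota equations of \cite{BFLMS}.

\section{Quantization Conditions}\label{sec:quant}

With $w$ and $v$ as above, \eqref{ode} reads
\[
\Big(\theta^L\langle w,v\rangle+\sum_{r<L}\theta^r\langle w,B_r(x)v\rangle\Big)\q_1(x)=0 .
\]
Taking $\langle w,v\rangle=1$ gives an operator $\D$. Since $\q_L\ne0$, formula \eqref{det} shows that $\q_1$ satisfies no holomorphic equation of order less than $L$. So $\D$ is unique, and
\begin{equation}\label{weak}
\langle w,B_r(x)v\rangle=b_r(x)\langle w,v\rangle\qquad\text{for all smooth vectors }v .
\end{equation}
The entries of $M$ have at most simple poles at the $t_a$ and are regular at $0$ and $\infty$. Hence $\D$ is Fuchsian.

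Locally we can write $\q_1=\sum_{a=1}^Lq_a\overline{q'_a}$, where the $q_a$ form a basis of the solution space $\mathcal S$ of $\D$ and the $q'_a$ are holomorphic. By \eqref{det} and the Cauchy--Binet formula,
\begin{equation}
\q_k=(-1)^{k(k-1)/2}\sum_{|I|=k}q_I\,\overline{q'_I}\,,
\end{equation}
where $q_I$ is the Wronskian of the $q_a$ with $a\in I$. The case $k=L$ shows that the $q'_a$ span a space $\mathcal S'$ of dimension $L$.

Since $\q_1$ is single-valued, $\overline{\mathcal S'}\cong\mathcal S^*$ as monodromy representations. By \eqref{adj} we also have $\overline{\q_1}=c_1\q_{L-1}$, where $c_1$ is locally a holomorphic function $c$ times an antiholomorphic one. Comparing holomorphic factors gives
\begin{equation}\label{Sprime}
\mathcal S'=c\cdot\mathrm{span}\{q_I:\ |I|=L-1\}.
\end{equation}
So $\mathcal S'\cong\mathcal S^*$ up to a character, and hence $\mathcal S\cong\overline{\mathcal S}$ up to a character. This condition replaces the Bethe equations. Theorem~\ref{T2} is proved.

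\subsection*{Real opers}

We turn to case (a) and first compute the exponents. At $x=0$ the matrix $M$ is triangular with diagonal entries $D_i$. At $x=\infty$ it is triangular with diagonal entries $D_i-\sum_aJ^a_{ii}$, and these sums vanish on $T$-invariant functions. So all exponents at both points are $0$.

At $t_a$ the indicial polynomial is, up to sign, the Capelli determinant of $J^a_{ij}+(L-j-s)\delta_{ij}$. It is central, with eigenvalue $\prod_j(\ell_j+L-j-s)$ for highest weight $\ell$. Half-densities on the flag variety have the infinitesimal character of $\ell_j=j-\frac{L+1}{2}$. So all exponents equal $\frac{L-1}{2}$, and $\D$ is an oper. Its Wronskian is a constant times $x^{-L(L-1)/2}$, and $c$ in \eqref{Sprime} is rational. The character above is therefore trivial, and $\D$ is real.

Every oper has irreducible monodromy. Otherwise consider the Wronskian of an invariant subspace of dimension $r$, with $0<r<L$. Its logarithmic derivative is rational, so its orders sum to zero over $\PP^1$. But its order is at least $-\binom r2$ at $0$, at least $\binom r2$ at $\infty$, at least $r(L-r)/2>0$ at each $t_a$, and nonnegative elsewhere. This is a contradiction.

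By \eqref{Sprime}, $\D$ determines $\mathcal S'$. By Schur's lemma it then determines $\q_1$ up to a constant, and \eqref{asym} fixes the constant. Formula \eqref{det} gives the other $\q_k$. This proves injectivity.

Next we prove discreteness, which for $L=2$ goes back to Faltings \cite{Faltings}. Conjugating by $x^{(L-1)/2}$ and dividing by $x^L$, regard an oper as a map from $\frac{1-L}2$-differentials to $\frac{1+L}2$-differentials. Its exponents are then $\frac{L-1}2$ at every marked point. A real oper $\D$ has a single-valued solution $\q=\sum_aq_a\overline{q'_a}$, where the $q'_a$ form a basis of solutions of the transpose $\D^t$.

Let $\tilde\D=\D+\delta$ be a second real oper, with such a solution $\tilde\q$. Then $\delta\q=\tilde\D\q$, while $\tilde\D^t$ annihilates $\overline{\delta\tilde\q}$. Integration by parts gives
\begin{equation}\label{green}
\int_X\overline{\delta\tilde\q}\ \delta\q=0 .
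\end{equation}
To justify this, note that the two opers have the same indicial polynomials. So at distance $r$ from a marked point $\delta\q$ and $\delta\tilde\q$ are bounded by a power of $\log(1/r)$. The boundary terms are bounded by $r$ times such a power.

Suppose now that real opers $\tilde\D\ne\D$ converge to $\D$. Along a subsequence $\delta/\Vert\delta\Vert\to\delta_0\neq0$. By irreducibility we can normalize so that $\tilde\q\to\q$, and the logarithmic bounds are uniform. Then \eqref{green} gives $\delta_0\q=0$. This is impossible, because $\delta_0$ has order less than $L$ and the $q_a$ and $q'_a$ are both linearly independent. The remaining statement \eqref{norm} of Theorem~\ref{T3} is proved in Appendix~\ref{app:top}.

\section{Conclusions and Outlook}

We realized the $\Q$-operators of principal series spin chains, and the genus zero Hecke operators of $PGL(L)$, as one commuting family of finite measures on a group. Finiteness came from two logarithmic forms without a common pole. Compactness came from the size of the group generated by the supports. The resulting discrete spectrum is governed by the determinant formula \eqref{det}, much as in the compact case.

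For $L>2$ two parts of the analytic Langlands conjecture remain open in this setting: multiplicity one, and the occurrence of every real oper. The positivity behind \eqref{green} suggests looking for a unitary separation of variables with wave functions $\det\Vert\delta_a\q_1(x_b)\Vert$, where $\delta_a$ runs over a basis of variations of the oper. Other Lie types and higher genus need a different idea, because our gauge uses the open orbit of $T$ in $\PP^{L-1}$.

\appendix

\section{The Form $\Omega$ is Logarithmic}\label{app:log}

In the chart $A=(1_k\,|\,C)$ we have $dV=dC$ and $\Delta_1=1$. Let $m_{pq}$ be the determinant of the largest square block of adjacent rows and columns of $C$ with upper right corner $(p,q)$. It depends only on entries weakly below and to the left of $(p,q)$. Moreover $\partial m_{pq}/\partial C_{pq}=\pm m_{p+1,q-1}$, where an absent minor is $1$. The Jacobian is therefore triangular, and
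\[
\bigwedge_{p,q}\dlog m_{pq}=\pm\,dC\Big/\prod_{p=1\ \text{or}\ q=L-k}m_{pq}.
\]
Up to signs and powers of $x$, the $L-1$ minors in the denominator are $\Delta_2,\dots,\Delta_L$.

\section{Comparison with Hecke Operators}\label{app:hecke}

We recall the definition from \cite{EFK1,EFK2}. The Hecke operator of the $k$-th fundamental coweight integrates a half-density over the modifications of a bundle along $k$-dimensional subspaces of its fibre at $x$. The integrand is made into a density by the Beilinson--Drinfeld isomorphism of line bundles on the Hecke correspondence, which is unique up to a constant for fixed $x$. The operators of the other dominant coweights are products of these.

The moduli space has $L$ components. We identify them by shifting the parabolic structure at $\infty$. A generic bundle with flags at $0$ and $\infty$ is then the bundle with fibres $\E_z$ and the two opposite coordinate flags. Its automorphism group is $T$. This gives the description in case (a).

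A regular difference operator of order $k$ is the same as a morphism from this bundle to its $k$-th shift which is an isomorphism at $0$ and $\infty$. So the modification along $V\subset\E_x$ is again generic exactly when all $\Delta_j(V)\ne0$. The remaining flags are then moved by the matrices $g(t_a)$, where $g$ has kernel $V$.

On this open set the Hecke operator integrates the pull-backs $g^*\psi$ against a density. That density is the absolute value of a nowhere vanishing algebraic volume form, or of the square root of the tensor square of one. The form does not depend on the remaining flags, because flag varieties are complete. It is invariant under $S$ up to a constant, because $S$ identifies the bundle with its simultaneous shift at $0$ and $\infty$.

The square of its ratio to $\Omega$ is thus a monomial of degree zero in the $\Delta_j(V)$ with equal exponents, and so it is constant. Now take $g=g_V$ and evaluate at the line $F\one$. The Jacobian on $\PP^{L-1}$ contributes $|\det g_V(1)|^{1/2}$, and the rest of the pull-back is $U(g_V)^{-1}$.

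Hence the Hecke operator is a nonzero multiple of $\Q_k(x)^*$, tensored with a cyclic shift of the $L$ components. The last assertion of Theorem~\ref{T1} follows from the others.

\section{The Largest Eigenvalue}\label{app:top}

In case (a) with $F=\C$ all $\Q_k(x)$ preserve positivity. By Section~\ref{sec:compact}, the supports of the measures representing the powers of $\Q_1^*\Q_1$ fill out an open subgroup of the connected group $\bar\Gamma(\C)$. This group is transitive on the product of flag varieties, so $\Q_1^*\Q_1$ is ergodic. By the Perron--Frobenius theorem \cite[Thm.~XIII.43]{RS} its top eigenvalue is simple, with a strictly positive eigenfunction. This function is then a joint eigenvector, with all $\q_k(x)>0$ and $\q_1(x)=\Vert\Q_1(x)\Vert$ for every $x$.

Put $h_k=\q_{k+1}\q_{k-1}/\q_k^2$ for $0<k<L$, and $h_0=h_L=0$. By \eqref{toda},
\[
h_k=-\partial\bar\partial\log\q_k,\qquad \partial\bar\partial\log h_k=2h_k-h_{k-1}-h_{k+1}.
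\]

Let $\zeta$ be a local coordinate at a marked point, and let $e$ be the exponent there. Both $\mathcal S$ and $\mathcal S'$ have bases with leading terms $\zeta^e\log^j\zeta$, $0\le j<L$. The pairing which gives $\q_1$ is non-degenerate and single-valued. So the leading part of $\q_1$ is $|\zeta|^ep(\log|\zeta|)$, where $p$ is a polynomial of degree exactly $L-1$. The Wronskian of $p,p',\dots,p^{(k-1)}$ has degree $d_k=k(L-k)$. In the coordinate $\zeta$ we therefore have
\[
h_k\sim\frac{d_k}{|\zeta|\log^2|\zeta|}\sim\frac{d_k}{\lambda^2}.
\]

We finish with the usual maximum principle for Toda systems. The functions $v_k=h_k\lambda^2/d_k-1$ tend to zero at all marked points. Since $\partial\bar\partial\log\lambda=-\lambda^{-2}$ and $2d_k-d_{k-1}-d_{k+1}=2$, they satisfy
\[
\lambda^2\,\partial\bar\partial\log(1+v_k)=2d_kv_k-d_{k-1}v_{k-1}-d_{k+1}v_{k+1}.
\]
At a positive maximum over $k$ and $x$, the right side would be at least $2v_k>0$ and the left side at most $0$. A negative minimum is excluded in the same way. So all $v_k$ vanish.

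It follows that $\log\big(\q_1\,|x|^{(L-1)/2}\lambda^{1-L}\big)$ is harmonic on $X$. It is bounded near the marked points, and hence constant. As $x\to\infty$ we have $\lambda\sim|x|^{1/2}\log|x|$, so \eqref{asym} fixes the constant and gives \eqref{norm}.

\end{document}
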